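\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cstu}{\mathrm{C}^*_u}
\newcommand{\cstar}{$\mathrm{C}^*$}
\DeclareMathOperator{\QI}{QI}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\Ideals}{Ideals}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{theoremi}{Theorem}
\renewcommand{\thetheoremi}{\Alph{theoremi}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}
\numberwithin{equation}{section}

\title{The rigidity problem for Higson coronas of groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove in ZFC that two finitely generated groups are quasi-isometric if and only if their Higson coronas are homeomorphic. Unless the groups are virtually cyclic, every such homeomorphism is a limit of quasi-isometries. It follows that a finitely generated group is determined up to quasi-isometry by the lattice of closed ideals of its uniform Roe algebra.
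\end{abstract}

\maketitle

\section{Introduction}

The Higson corona is a compact space which records the behaviour at infinity of a metric space. We ask how much geometry can be recovered from its topology.

A metric space is \emph{uniformly locally finite} (u.l.f.) if its balls of any given radius have uniformly bounded cardinality. Our examples are connected graphs of bounded degree, and especially Cayley graphs of finitely generated groups. For such graphs, coarse equivalences are the same as \emph{quasi-isometries}: Lipschitz maps which have a Lipschitz inverse up to bounded distance.

\begin{definition}
Let $X$ be a u.l.f.\ metric space. A bounded function $h\colon X\to\mathbb C$ is \emph{slowly oscillating} if, for every $r$, the diameter of $h(B_r(x))$ tends to $0$ as $x\to\infty$. These functions form a \cstar-algebra $C_h(X)$, whose spectrum is the \emph{Higson compactification} of $X$. The \emph{Higson corona} $\nu X$ is the spectrum of $C_\nu(X)=C_h(X)/C_0(X)$.
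\end{definition}

The corona is tied to the \emph{uniform Roe algebra} $\cstu(X)$, the norm closure of the bounded operators of finite propagation on $\ell_2(X)$. Indeed, $C_\nu(X)$ is the center of $\cstu(X)/\mathcal K(\ell_2(X))$ by \cite[Proposition 3.6]{BBFVW}. Writing $\Ideals(A)$ for the lattice of closed two-sided ideals of $A$, one has the following implications (see \cite{BNW} for the first and \S\ref{ss:ideals} for the last):
\begin{equation}\label{eq:chain}
\begin{aligned}
X,Y\text{ coarsely equivalent}&\ \Longrightarrow\ \cstu(X),\cstu(Y)\text{ Morita equivalent}\\
&\ \Longrightarrow\ \Ideals(\cstu(X))\cong\Ideals(\cstu(Y))\\
&\ \Longrightarrow\ \nu X\cong\nu Y.
\end{aligned}
\end{equation}

The top of this chain is now well understood. Following work of \v{S}pakula and Willett \cite{SW}, the first implication was reversed in \cite{BBFKVW}, and Roe algebras were treated in \cite{MV}. Vignati \cite{V26} then proved that isomorphic uniform Roe algebras come from bijectively coarsely equivalent spaces, and Zhang \cite{Zhang} extended this to nonmetrizable u.l.f.\ coarse spaces. These arguments start from a unitary which implements the isomorphism. The key step of \cite{V26} controls that unitary through the homeomorphism it induces on Higson coronas. It is natural to ask whether the homeomorphism alone is enough.

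\begin{problem}[Rigidity of Higson coronas]\label{prob:main}
If $\nu X$ and $\nu Y$ are homeomorphic, must $X$ and $Y$ be coarsely equivalent?
\end{problem}

For arbitrary u.l.f.\ spaces the answer is independent of ZFC. Under the Continuum Hypothesis (CH), all unbounded u.l.f.\ spaces of asymptotic dimension zero have the same corona \cite{Protasov}, and rigidity fails even for the quotients $\cstu(X)/\mathcal K(\ell_2(X))$ \cite{BF}. In the other direction, Vignati \cite{V25} obtained a positive answer from the Open Colouring Axiom and Martin's Axiom. That theorem is the closest predecessor of ours; see \cite{BFV} for an earlier noncommutative counterpart. Without extra axioms, the corona was known to detect particular invariants, such as connectedness at infinity \cite{Weighill} and the value of the asymptotic dimension when it is finite \cite{Dr}.

We show that for groups no extra axiom is needed.

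\begin{theoremi}\label{thmi:main}
Two finitely generated groups are quasi-isometric if and only if their Higson coronas are homeomorphic.
\end{theoremi}

This follows from a description of all the homeomorphisms, for which only one of the two spaces has to be a group. Finite groups count as virtually cyclic.

\begin{theoremi}\label{thmi:approx}
Let $G$ be a finitely generated group which is not virtually cyclic, let $Y$ be a connected graph of bounded degree, and let $\Phi\colon C_\nu(Y)\to C_\nu(G)$ be a $^*$-isomorphism. For every separable subalgebra $A\subseteq C_\nu(Y)$ there is a quasi-isometry $f\colon G\to Y$ such that
\[
\Phi([h])=[h\circ f]\quad\text{for all }[h]\in A.
\]
\end{theoremi}

Under CH this fails for $G=\Z$ (see \S\ref{ss:remarks}), so the restriction on $G$ cannot be dropped.

We give two corollaries. First, all the implications in \eqref{eq:chain} are equivalences for groups. Thus the hypothesis of Morita equivalence in the rigidity theorem of \cite{BBFKVW} can be replaced by a purely order theoretic one.

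\begin{theoremi}\label{thmi:ideals}
Two finitely generated groups $G$ and $H$ are quasi-isometric if and only if $\cstu(G)$ and $\cstu(H)$ have isomorphic lattices of closed ideals.
\end{theoremi}

Second, we compute the homeomorphism group of the corona. Let $\QI(G)$ be the group of quasi-isometries of $G$ modulo bounded distance. For a \emph{gauge} $\lambda$, that is, a function which tends slowly and regularly to infinity (see \S\ref{S:prelim}), let $N_\lambda$ be the normal subgroup of classes of maps $f$ with $d(f(x),x)=O(\lambda(x))$.

\begin{theoremi}\label{thmi:homeo}
Let $G$ be a finitely generated group which is not virtually cyclic. Then
\[
\Homeo(\nu G)\cong\varprojlim_\lambda\QI(G)/N_\lambda .
\]
The canonical map $\QI(G)\to\Homeo(\nu G)$ is an isomorphism if $\QI(G)$ is countable, or if $G$ acts geometrically on an irreducible symmetric space of noncompact type and rank at least two.
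\end{theoremi}

For example, let $G$ be the extended mapping class group of a closed orientable surface of genus at least three. Then $\QI(G)\cong G$ by \cite{BKMM}, so $\Homeo(\nu G)\cong G$ in every model of ZFC. By contrast, under CH the \v{C}ech--Stone remainders of $\N$ and of $\mathbb R^n$ have $2^{2^{\aleph_0}}$ homeomorphisms \cite{Rudin,V17}.

After an outline of the argument in \S\ref{ss:strat}, we study in \S\ref{S:prelim} how homeomorphisms of coronas act on connected sets. Theorems~\ref{thmi:main} and~\ref{thmi:approx} are proved in \S\ref{S:main}, and Theorems~\ref{thmi:ideals} and~\ref{thmi:homeo} in \S\ref{S:cor}.

\subsection{The strategy}\label{ss:strat}
Identify $\nu G$ with $\nu Y$. We look for a map $G\to Y$ which induces this identification up to an error growing as slowly as we wish. The obstacle is that a sparse subset of $G$ has corona $\beta\N\setminus\N$, and under CH this space has many homeomorphisms which no map of $\N$ induces.

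Our first observation removes the obstacle when the points are the origins of mutually diverging rays. The corona does not see an individual point, but it does see an individual ray. Following the image of each ray back from infinity gives an actual map on the origins (Proposition~\ref{prop:rays}). In a group, random paths supply such rays for every sufficiently thin set, for example for widely spaced points on a geodesic. We can therefore count such points in the corona, and deduce that distances are distorted at most linearly (Proposition~\ref{prop:dist}).

A fine net in an amenable group has too many points for each to have its own ray. Instead, we arrange the net into a tree and write a label near each vertex, using counted points as digits. The label names the parent of the vertex and the group element which leads from one to the other. These labels can be read in $Y$, and multiplying them along branches recovers the position of each vertex (Proposition~\ref{prop:nets}). A compactness argument then produces a quasi-isometry.

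As in \cite{V25,V26}, uniform estimates are obtained by diagonalising against sparse sequences. Our intermediate maps resemble the sublinearly bi-Lipschitz equivalences of Cornulier \cite{Cornulier}.

\section{Connected sets and their images}\label{S:prelim}

Throughout this section $X$ and $Y$ are infinite connected graphs of bounded degree. We fix a homeomorphism between their coronas and use it to identify them: $\nu X=\nu Y=\nu$.

Each graph has a base point, and $|x|$ is the distance from $x$ to it. A set of vertices is \emph{connected} if the subgraph it induces is. A \emph{ray} is an injective infinite path. `Almost all' means all but finitely many. A sequence of sets \emph{tends to infinity} if each finite set meets only finitely many of its terms.

A \emph{gauge} is a function $\rho(x)=\ell(|x|)$, where $\ell\colon[0,\infty)\to[1,\infty)$ is nondecreasing, concave and unbounded, and $\ell(t)=O(\log t)$. Gauges can be arbitrarily slow: given finite sets $F_k$ and reals $s_k\to\infty$, some gauge is at most $s_k$ on $F_k$ for almost all $k$. A statement holds for \emph{small} gauges if it holds for all gauges which are eventually below some fixed one. By concavity, $d(x_n,x_n')=o(|x_n|)$ implies $\rho(x'_n)/\rho(x_n)\to1$. We write
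\[
B_\rho(x)=B_{\rho(x)}(x)\quad\text{and}\quad A[\rho]=\bigcup_{x\in A}B_\rho(x).
\]

For a subset $A$ of either graph, let $A^\nu$ be the intersection of its closure in the Higson compactification with $\nu$. Then $(A\cup A')^\nu=A^\nu\cup A'^\nu$, and $A^\nu$ is empty exactly when $A$ is finite. Two subsets $A,A'$ of the same graph satisfy $A^\nu\cap A'^\nu=\emptyset$ exactly when they \emph{diverge}, meaning that $B_r(A)\cap A'$ is finite for all $r$ (see \cite{DKU}). Normality of the compactification gives:
\begin{equation}\label{eq:normal}
\begin{gathered}
\text{if $O_0,O_1\subseteq\nu$ are open and cover $A^\nu$,}\\
\text{then $A=A_0\sqcup A_1$ with $A_i^\nu\subseteq O_i$.}
\end{gathered}
\end{equation}

Let $A$ and $U$ be subsets of the graphs, not necessarily of the same one. We write
\[
A\Subset U\quad\text{if}\quad A^\nu\cap(U^c)^\nu=\emptyset.
\]
This implies $A^\nu\subseteq U^\nu$, so $\Subset$ is transitive. Within one graph it means that, for every $r$, we have $B_r(v)\subseteq U$ for almost all $v\in A$. For instance, $A\Subset A[\rho]\Subset A[2\rho]$. If $A\Subset U$, then \eqref{eq:normal}, applied to the whole of either graph, gives a set $E$ in that graph with $A\Subset E\Subset U$. Consequently $A[\rho]\Subset U$ for small gauges $\rho$.

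A partition $U=U_0\sqcup U_1$ is a \emph{cut} if only finitely many edges join its two parts.

\begin{lemma}\label{lem:cut}
If $A\Subset U$ and $U=U_0\sqcup U_1$ is a cut, then there is a cut $A=A_0\sqcup A_1$ with $A_i\Subset U_i$.
\end{lemma}
\begin{proof}
Choose $E\subseteq U$ with $A\Subset E\Subset U$. Since balls are connected, $E\cap U_i\Subset U_i$. The open sets $\nu\setminus(U_i^c)^\nu$ therefore cover $A^\nu$. They are disjoint, because $U_0^c\cup U_1^c$ is the whole graph. Hence the two sets given by \eqref{eq:normal} diverge.
\end{proof}

For a family of sets $(N_i)_{i\in I}$ and $L\subseteq I$, we put $N_L=\bigcup_{i\in L}N_i$.

\begin{lemma}\label{lem:ray}
Let $(N_i)_{i\in I}$ be disjoint subsets of one of the graphs, no two of them joined by an edge. If $R$ is a ray in either graph and $R\Subset N_I$, then $R\Subset N_i$ for some $i$. In particular, if every $N_i$ is finite and $U\Subset N_I$, then all components of $U$ are finite.
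\end{lemma}
\begin{proof}
Choose $\rho$ with $R[\rho]\Subset N_I$. The balls $B_\rho(v)$, for $v\in R$, are connected and tend to infinity, and consecutive ones intersect. So every cut of $R[\rho]$ has a finite part. By Lemma~\ref{lem:cut}, for every $L\subseteq I$ we have $R[\rho]\Subset N_L$ or $R[\rho]\Subset N_{I\setminus L}$.

Choose $A\subseteq N_I$ with $R\Subset A\Subset R[\rho]$. Then $A$ is infinite, and for every $L$ it is almost contained in $N_L$ or in $N_{I\setminus L}$. It cannot meet infinitely many $N_i$, as these could be divided into two infinite classes. Thus some $A\cap N_i$ is infinite, and the alternative for $L=\{i\}$ gives $R[\rho]\Subset N_i$. The last statement follows since an infinite connected set contains a ray.
\end{proof}

A family $(Q_i)_{i\in I}$ of subsets of $X$ is \emph{scattered} if, for every $r$, there are only finitely many tuples $(i,j,v,v')$ with $i\ne j$, $v\in Q_i$, $v'\in Q_j$ and $d(v,v')\le r$. A set is scattered if the family of its singletons is. For a scattered family, $Q_L$ and $Q_{I\setminus L}$ always diverge, and $(Q_i[\rho])$ is scattered for small gauges. The last two lemmas apply to scattered families, after finitely many vertices are deleted.

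\begin{definition}
Let $y_n\in Y$ and $Q_n\subseteq X$ for $n\in\N$. We write $y_n\prec Q_n$ if $y_n\to\infty$ and
\[
\{y_n\mid n\in M\}^\nu\subseteq Q_M^\nu\quad\text{for every }M\subseteq\N.
\]
\end{definition}

To prove $y_n\prec Q_n$, it is enough to show that every subsequence has a further subsequence with this property. Indeed, if the inclusion fails for $M$, then $\{y_n\mid n\in M'\}^\nu$ is disjoint from $Q_M^\nu$ for some infinite $M'\subseteq M$. We will therefore pass to subsequences freely, both for this relation and for statements about almost all $n$.

\begin{lemma}\label{lem:conn}
Let $(N_i)_{i\in I}$ be a scattered family in $X$.
\begin{enumerate}[label=\textup{(\arabic*)}]
\item If $y_n\prec N_{i_n}$ and $y_n\prec N_{i_n'}$, then $i_n=i_n'$ for almost all $n$.
\item If $y_n\prec Q_n$ and $y_n\prec Q_n'$ for finite sets tending to infinity, then $d(Q_n,Q_n')$ is bounded.
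\item Let $Q_n\subseteq X$ be connected sets tending to infinity, with $Q_\N\Subset U\subseteq Y$. If $y_n\prec Q_n$ and $y_n'\prec Q_n$, then $y_n$ and $y_n'$ lie in the same component of $U$ for almost all $n$.
\item Let $C_n\subseteq Y$ be connected sets tending to infinity, with $C_\N\Subset N_I$. If $y_n,y_n'\in C_n$ and $y_n\prec N_{i_n}$, then $y_n'\prec N_{i_n}$.
\end{enumerate}
\end{lemma}
\begin{proof}
If $a_n\ne b_n$ for infinitely many $n$, then some set contains $a_n$ and omits $b_n$ for infinitely many $n$. (By Fatou's lemma, a random set does so with probability at least $1/4$.)

If (1) fails, this gives $L\subseteq I$ and an infinite $M$ with $\{y_n\mid n\in M\}^\nu\subseteq N_L^\nu\cap N_{I\setminus L}^\nu=\emptyset$, which is absurd. If (2) fails, then along a subsequence the sets $Q_n$ and $Q_n'$ together form a scattered family, contrary to (1).

In (3), almost all $y_n$ and $y_n'$ lie in $U$. If the conclusion fails, there are an infinite $M$ and a partition $U=U_0\sqcup U_1$ into unions of components such that $y_n\in U_0$ and $y_n'\in U_1$ for $n\in M$. Lemma~\ref{lem:cut} gives a cut of $Q_\N$, and almost every $Q_n$ lies in one of its parts. After shrinking $M$ we have $Q_M\Subset U_i$ for a single $i$. Then $y_n,y_n'\in U_i$ for almost all $n\in M$, a contradiction.

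For (4), fix $M$ and let $L=\{i_n\mid n\in M\}$. Take a cut $C_\N=A_0\sqcup A_1$ with $A_0\Subset N_L$ and $A_1\Subset N_{I\setminus L}$. For almost all $n\in M$ we have $y_n\in A_0$, and hence $C_n\subseteq A_0$.
\end{proof}

Let $(Q_i)_{i\in I}$ be a scattered family of finite connected sets, and let $\rho$ be so small that $(Q_i[2\rho])$ is scattered. Choose $U\subseteq Y$ with $Q_I[\rho]\Subset U\Subset Q_I[2\rho]$. The components of $U$, together with the singletons outside $U$, are called the \emph{cells} of $(Q_i)$. They are finite by Lemma~\ref{lem:ray}. By Lemma~\ref{lem:conn}, if $y_n\prec Q_{i_n}[\rho]$ and $y_n'\prec Q_{i_n'}[\rho]$, then for almost all $n$
\begin{equation}\label{eq:cells}
i_n=i_n'\quad\Longleftrightarrow\quad y_n\text{ and }y_n'\text{ lie in the same cell.}
\end{equation}

\begin{definition}
A sequence $(y_n)$ in $Y$ \emph{$\rho$-shadows} a sequence $(x_n)$ in $X$ if $x_n\to\infty$ and $y_n\prec B_\rho(x_n)$. A \emph{$\rho$-lift} of $P\subseteq X$ is a finite-to-one map $f\colon P\to Y$ such that $f(A)^\nu\subseteq A[\rho]^\nu$ for all $A\subseteq P$. Equivalently, $(f(x_n))$ $\rho$-shadows $(x_n)$ whenever $x_n\to\infty$ in $P$. We call $P$ \emph{liftable} if it has a $\rho$-lift for every gauge $\rho$.
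\end{definition}

Finite sets are liftable, and so are subsets and finite unions of liftable sets. The next result produces infinite examples.

\begin{prop}\label{prop:rays}
The origins of a scattered family of rays in $X$ form a liftable set.
\end{prop}
\begin{proof}
Let $(R_i)_{i\in I}$ be the family. Discarding finitely many rays, we assume that the origins $x_i$ are distinct. Put $P_L=\{x_i\mid i\in L\}$. Let $\rho$ be so small that the sets $N_i=R_i[\rho]$ form a scattered family, and choose $U\subseteq Y$ with $R_I\Subset U\Subset N_I$.

Divide $U$ into the union of its finite components and the union of its infinite ones, and apply Lemma~\ref{lem:cut}. By Lemma~\ref{lem:ray}, the part of $R_I$ which corresponds to the finite components contains no ray. But an infinite part of a cut of $R_I$ contains a tail of some $R_i$. So this part is finite, and we may assume that all components of $U$ are infinite.

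For each finite set $F$, the set $U\setminus F$ now has only finitely many finite components. Hence we can choose, for each $y\in U$, a ray $\gamma_y\subseteq U$ starting at $y$, in such a way that $\gamma_y$ tends to infinity with $y$. By Lemma~\ref{lem:ray} there is $\iota(y)\in I$ with $\gamma_y\Subset N_{\iota(y)}$.

Given $L\subseteq I$, take a cut $U=U_0\sqcup U_1$ with $U_0\Subset N_L$ and $U_1\Subset N_{I\setminus L}$. For almost all $y$, the whole of $\gamma_y$ lies in the same part as $y$. Thus $U_0$ and $\iota^{-1}(L)$ differ by a finite set, and
\[
\iota^{-1}(L)\Subset N_L\quad\text{for every }L\subseteq I.
\]

Choose $E\subseteq U$ with $P_I\Subset E\Subset P_I[\rho]$. Since $P_I^\nu\subseteq E^\nu\subseteq N_{\iota(E)}^\nu$, the set $\iota(E)$ is cofinite in $I$. For $i\in\iota(E)$ pick $f(x_i)\in E\cap\iota^{-1}(i)$, and define $f$ arbitrarily at the remaining origins. For every $L$,
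\[
f(P_L)^\nu\subseteq P_I[\rho]^\nu\cap N_L^\nu\subseteq P_L[\rho]^\nu,
\]
because $P_{I\setminus L}[\rho]$ diverges from $N_L$.
\end{proof}

For the rest of this section we assume the following condition, which will be verified for groups in \S\ref{S:main}:
\begin{equation}\tag{D}\label{eq:D}
\text{every infinite subset of $X$ has an infinite liftable subset.}
\end{equation}

\begin{lemma}\label{lem:copy}
Let $S\subseteq X$ be infinite and scattered. For every small gauge $\rho$ there are a set $J\subseteq Y$, called a \emph{copy} of $S$, and a map $\pi\colon Y\to J$ with the following properties. Here `shadows' means `$\rho$-shadows'.
\begin{enumerate}[label=\textup{(\alph*)}]
\item If $(y_n)$ shadows a sequence $(x_n)$ in $S$, then so does $(\pi(y_n))$.
\item Every sequence in $J$ tending to infinity has a subsequence which shadows a sequence in $S$.
\item If sequences $(j_n),(j_n')$ in $J$ shadow sequences $(x_n),(x_n')$ in $S$, then for almost all $n$ we have $j_n=j_n'$ exactly when $x_n=x_n'$.
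\end{enumerate}
\end{lemma}
\begin{proof}
Let $U$ define the cells of the family of singletons of $S$, and choose $E\subseteq U$ with $S\Subset E\Subset S[\rho]$. Form $J$ by taking one point of $E$ from each cell which meets $E$. Let $\pi$ send such a cell to the chosen point, and define $\pi$ arbitrarily elsewhere. Then (c) follows from \eqref{eq:cells}.

We observe that if $(y_n)$ shadows a sequence $(x_n)$ in $S$, and $j_n\in J$ lies in the cell of $y_n$, then $(j_n)$ shadows $(x_n)$. Indeed, Lemma~\ref{lem:conn}(4) gives $j_n\prec B_{2\rho}(x_n)$. Moreover $J^\nu\subseteq S[\rho]^\nu$, and $A[2\rho]$ diverges from $(S\setminus A)[\rho]$ for every $A\subseteq S$.

For (a), use \eqref{eq:D} to pass to a subsequence whose range is liftable. A lift for a gauge $\rho'\le\rho$ with $S[\rho']\Subset E$ gives a shadow of $(x_n)$ which is eventually in $E$. By \eqref{eq:cells}, the cell of $y_n$ meets $E$ for almost all $n$, and the observation applies.

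For (b), let $U_0$ be the union of the cells of the given points $j_n$. Take a cut $S[\rho]=A_0\sqcup A_1$ with $A_0\Subset U_0$ and $A_1\Subset U\setminus U_0$. Since $J^\nu\subseteq S[\rho]^\nu$, the set $A_0$ is infinite. It therefore contains $B_\rho(x_k)$ for some sequence $x_k\to\infty$ in $S$. By \eqref{eq:D} we may assume that $(x_k)$ has a shadow. The terms of this shadow eventually lie in $U_0$, say in the cells of $j_{n_k}$, and $n_k\to\infty$. By the observation, $(j_{n_k})$ shadows $(x_k)$.
\end{proof}

\begin{definition}
A function $h$ on a scattered set $S\subseteq X$ is \emph{readable} if there are a gauge $\rho$ and a function $h'$ on $Y$ with the following property: whenever $(y_n)$ $\rho$-shadows a sequence $(x_n)$ in $S$, we have $h'(y_n)=h(x_n)$ for almost all $n$. We then say that $h'$ \emph{reads} $h$.
\end{definition}

Decreasing $\rho$ or changing finitely many values of $h$ preserves this property. Any function of finitely many readable functions is readable.

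\begin{lemma}\label{lem:read}
If the identity map of a scattered set $S$ is readable, then $S$ is liftable.
\end{lemma}
\begin{proof}
We may assume that $S$ is infinite. Let $a$ read the identity, and let $J$ be a copy of $S$ for a small gauge $\rho$. By \eqref{eq:D} and Lemma~\ref{lem:copy}(a), almost every $x\in S$ belongs to $a(J)$. For such $x$ pick $f(x)\in J$ with $a(f(x))=x$. If $x_n\to\infty$ in $S$, then by Lemma~\ref{lem:copy}(b) a subsequence of $(f(x_n))$ shadows some $(x_n')$ in $S$. Eventually $x_n'=a(f(x_n))=x_n$. Hence $f$ is a $\rho$-lift.
\end{proof}

\section{The main result}\label{S:main}

We prove the following form of Theorem~\ref{thmi:approx}.

\begin{theorem}\label{thm:main}
Let $X$ be a Cayley graph of a finitely generated group $G$ which is not virtually cyclic. Let $Y$ be a connected graph of bounded degree, and identify $\nu X$ with $\nu Y$ by any homeomorphism. For every gauge $\lambda$, some quasi-isometry $X\to Y$ is a $\lambda$-lift of $X$.
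\end{theorem}

We base $X$ at the identity $e$ and put $V(r)=|B_r(e)|$. By Gromov's theorem \cite{Gromov}, in the form proved in \cite{vdDW}, a group for which $V(r)$ is polynomially bounded along an unbounded sequence of radii is virtually nilpotent. By \cite{Bass}, the growth of such a group is comparable to $r^d$ for an integer $d$, and $d\geq 4$ unless the group is virtually abelian. The conclusion of Theorem~\ref{thm:main} is unchanged when $X$ is replaced by a quasi-isometric graph. So we may assume that either $X=\Z^d$ with $d\in\{2,3\}$, or
\begin{equation}\label{eq:growth}
V(r)\ge c_0r^4\quad\text{for some $c_0>0$ and all $r$.}
\end{equation}

\subsection{Finding rays}

The abelian case can be handled in coordinates.

\begin{prop}\label{prop:abelian}
If $X=\Z^d$ with $d\ge2$, then every scattered set is liftable.
\end{prop}
\begin{proof}
First consider points $a_k=(t_k,h_k,\dots)$, where $(t_k)$ is increasing, $t_{k+1}-t_k\to\infty$, and $|h_l-h_k|\le2|t_l-t_k|$ for all $k,l$. Choose a strictly increasing sequence $\theta_k\in(0,1/4)$, and take the half-lines $a_k+s(\theta_k,1,0,\dots)$, for $s\ge0$. The functional $v\mapsto v_1-\theta_kv_2$ is constant on the $k$-th half-line. For $l>k$, at parameter $s$ on the $l$-th half-line, it exceeds this constant by at least
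\[
(t_l-t_k)/2+(\theta_l-\theta_k)s.
\]
Lattice rays from the $a_k$ which stay within distance $2$ of these half-lines therefore form a scattered family. By Proposition~\ref{prop:rays}, $\{a_k\}$ is liftable.

Let $K=\{v\in\mathbb R^d\mid v_1\ge|v_i|\text{ for all }i\}$. Finitely many symmetric images of $K$ cover $\Z^d$, and it suffices to treat $K$. Every infinite subset of $K\cap\Z^d$ contains a sequence as above, obtained by requiring $t_{k+1}\ge3t_k>0$. This proves \eqref{eq:D}.

Now let $S\subseteq K$ be scattered. Put $\phi_1(v)=v_1$ and $\phi_i(v)=v_1+v_i/2$ for $i\ge2$. These functionals are linearly independent, and each is comparable to $|v|$ on $K$. Given integers $0=t_0<t_1<\cdots$, let $\kappa_i(x)$ be the index $k$ with $t_k\le\phi_i(x)<t_{k+1}$. If $t_{k+1}-t_k\to\infty$ slowly enough, then $(\kappa_1,\dots,\kappa_d)$ is injective on a cofinite subset of $S$. Dividing $S$ into $2^d$ parts, we assume that each $\kappa_i$ has constant parity. By Lemma~\ref{lem:read}, it remains to read each $\kappa_i$.

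For $k$ of the given parity, let $Q_k$ consist of the lattice points within sup-distance $1$ of the bounded convex set $K\cap\{t_k\le\phi_i<t_{k+1}\}$. These finite connected sets form a scattered family, and $Q_k$ contains $a_k=(t_k,0,\dots,0)$. Take their cells and a lift $f$ of $\{a_k\}$, for one small gauge. Let $\kappa'(y)$ be the least $k$ such that $f(a_k)$ lies in the cell of $y$, or $0$ if there is none. By \eqref{eq:cells}, $\kappa'$ reads $\kappa_i$.
\end{proof}

We return to general $X$. For $P\subseteq X$ let
\[
w(x,P)=\sum_{x'\in P\setminus\{x\}}d(x,x')^{-3/2}.
\]
Call $P$ \emph{thin} if $w(x,P)\to0$ as $x\to\infty$ in $P$. Thin sets are scattered. Call $P$ \emph{linear} if there is a vertex such that every sphere around it contains at most one point of $P$.

\begin{lemma}\label{lem:thin}
Let $S$ be scattered. Every linear subset of $S$ is thin. If $(P_m)$ is a sequence of linear subsets of $S$ tending to infinity, then $P_M$ is thin for some infinite $M$.
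\end{lemma}
\begin{proof}
If $P$ is linear and $D=d(x,P\setminus\{x\})$, then
\[
w(x,P)\le\sum_{k\in\Z}\max(|k|,D)^{-3/2}\le7D^{-1/2}.
\]
Since $s(x)=d(x,S\setminus\{x\})$ tends to infinity on $S$, this gives the first statement. For the second, choose $m_1<m_2<\cdots$ such that $P_{m_i}$ is at distance at least $4^i$ from the finite set $\{x\in S\mid s(x)<4^i\}$. With $M=\{m_i\}$ and $x\in S$,
\[
w(x,P_M)\le7\sum_i\max(4^i,s(x))^{-1/2},
\]
which tends to $0$ as $x\to\infty$.
\end{proof}

We use a familiar kind of random path, with independent increments of doubling size, together with Haxell's theorem \cite{Haxell}. That theorem says that if the vertices of a finite graph of maximum degree at most $\Delta$ are partitioned into nonempty classes of size at least $2\Delta$, then one can choose pairwise nonadjacent vertices, one from each class.

\begin{prop}\label{prop:thin}
Every thin subset of $X$ is liftable. In particular, \eqref{eq:D} holds.
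\end{prop}
\begin{proof}
By Proposition~\ref{prop:abelian} we may assume \eqref{eq:growth}. For $i\ge1$ let $\Omega_i$ be a ball of radius $2^i$ whose center has length $2^{i+1}$. Give $\Omega=\prod_i\Omega_i$ the product of the uniform measures. Fix a geodesic $[e,g]$ for each $g\in G$, and for $\omega=(g_1,g_2,\dots)\in\Omega$ put
\[
W_i(\omega)=g_1\cdots g_{i-1}[e,g_i].
\]
The set $W_1\cup\dots\cup W_i$ lies in $B_{2^{i+3}}(e)$ and has at most $2^{i+3}$ points. Condition on all coordinates except $g_{i-1}$. For $i\ge2$ and any $v\in G$ this gives
\[
\mathbb P(v\in W_i)\le 2^{i+2}/V(2^{i-1})\le C2^{-3i}.
\]
After enlarging $C$, the final bound also holds for $i=1$.

Let $u_i$ be the largest integer with $V(u_i)\le2^{i/2}$. For $x\neq x'$, say that $(x,\omega)$ and $(x',\omega')$ \emph{conflict at level $i$} if
\[
d(xW_i(\omega),x'W_j(\omega'))\le u_i\quad\text{for some }j\le i,
\]
or if this holds with the two pairs exchanged. Such a conflict requires $d(x,x')\le2^{i+5}$. For independent $\omega$ and $\omega'$, its probability is at most $2\cdot2^{i+3}\cdot2^{i/2}\cdot C2^{-3i}$. Summing over $i$, the probability of a conflict at some level is at most $C'd(x,x')^{-3/2}$.

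Let $P$ be thin. After removing finitely many points, $C'w(x,P)\le1/8$ on $P$. Fix a finite $F\subseteq P$ and $m\in\N$, and put $N=|\Omega_1\times\dots\times\Omega_m|$. Join two elements of $F\times\Omega_1\times\dots\times\Omega_m$ if they conflict at a level $i\le m$. In the class of each $x\in F$ the average degree is at most $N/8$, so at least $N/2$ elements of the class have degree at most $N/4$. Haxell's theorem, applied to these elements, gives a choice without conflicts up to level $m$. By compactness of $\Omega^P$, there is a choice $(\omega_x)_{x\in P}$ without any conflict.

The sets $\bigcup_ixW_i(\omega_x)$, for $x\in P$, form a scattered family. Indeed, if $x\ne x'$ and $d(xW_i(\omega_x),x'W_j(\omega_{x'}))\le r$, then $u_{\max(i,j)}<r$. This bounds $i$, $j$ and $d(x,x')$, and so leaves finitely many possibilities. Each of these sets is infinite and connected, and hence contains a ray starting at $x$. Proposition~\ref{prop:rays} applies.

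Finally, every infinite set has an infinite subset which is scattered and linear, and so \eqref{eq:D} follows from Lemma~\ref{lem:thin}.
\end{proof}

\subsection{Comparing distances}

\begin{prop}\label{prop:dist}
Suppose that $r_n\to\infty$, $r_n=o(|x_n|)$ and $y_n\prec B_{r_n}(x_n)$.
\begin{enumerate}[label=\textup{(\arabic*)}]
\item If $y_n'\prec B_{r_n}(x_n)$, then $d(y_n,y_n')=O(r_n)$.
\item If $d(y_n,y_n')=O(r_n)$ and $R_n/r_n\to\infty$, then $y_n'\prec B_{R_n}(x_n)$.
\end{enumerate}
\end{prop}
\begin{proof}
We may take the $r_n$ to be integers.

(1) Suppose not. After passing to a subsequence, $d(y_n,y_n')\ge q_n^2r_n$ with $3\le q_n\to\infty$, and the balls $B_{2r_n}(x_n)$ form a scattered family. Put $D_n=B_{r_n}(x_n)$, and choose $E\subseteq U\subseteq Y$ with
\[
D_\N\Subset E\Subset U\Subset\bigcup_nB_{2r_n}(x_n).
\]
By Lemmas~\ref{lem:ray} and~\ref{lem:conn}(3), we may assume that $y_n$ and $y_n'$ lie in one finite component $C_n$ of $U$, and that the $C_n$ are distinct.

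Define $F(y)=d(y,y_n)/q_n$ on $C_n$, and $F=0$ on the rest of $U$. For $i=0,1$ put
\[
U_i=\{y\in U\mid\dist(F(y),2\Z+i)\le3/4\}.
\]
On each component of $U_i$ the function $F$ varies by at most $3/2$. The sets $E_i=\{y\in E\mid\dist(F(y),2\Z+i)\le1/2\}$ cover $E$, and $E_i\Subset U_i$ since $q_n\to\infty$. By \eqref{eq:normal}, we can write $D_\N=A_0\sqcup A_1$ with $A_i\Subset U_i$.

Let $W=\bigcup_n(C_n\cap B_{r_n}(y_n))$, and choose $A\subseteq X$ with $\{y_n\}\Subset A\Subset W$. Since $y_n\prec D_n$, the set $A$ meets almost every $D_n$. Thus there are $a_n\in D_n$ with $\{a_n\}\Subset W$. Define $W'$ and $a_n'$ in the same way from $y_n'$. Choose positive integers $u_n\to\infty$, with $u_n\le r_n$, which grow so slowly that
\[
\bigcup_nB_{2u_n}(A_i\cap D_n)\Subset U_i,\qquad
\bigcup_nB_{2u_n}(a_n)\Subset W,\qquad
\bigcup_nB_{2u_n}(a_n')\Subset W'.
\]

Take geodesics from $x_n$ to $a_n$ and to $a_n'$, and mark on them the points whose distance from $x_n$ is a multiple of $u_n$. By two applications of Lemma~\ref{lem:thin}, and Proposition~\ref{prop:thin}, the marks form a liftable set along a subsequence. Let $f$ be a lift for a gauge which is eventually at most $u_n$ on $D_n$.

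By Lemma~\ref{lem:conn}(3), for almost all $n$ the images of the marks in $D_n$ lie in $C_n$, and the images of any two consecutive marks lie in one component of $U_0$ or of $U_1$. The images of the two extreme marks lie in $W$ and $W'$, respectively. There are at most $2r_n$ consecutive pairs. Adding up the variation of $F$ gives
\[
d(y_n,y_n')\le2r_n+3q_nr_n,
\]
a contradiction.

(2) Increase $r_n$ by a constant factor, decrease $R_n$, and pass to a subsequence. We may then assume that $d(y_n,y_n')\le r_n$, that $R_n=4q_n^2r_n=o(|x_n|)$ for integers $q_n\to\infty$, and that the balls $D_n=B_{R_n}(x_n)$ form a scattered family. Choose $U\subseteq Y$ with
\[
\bigcup_nB_{R_n/2}(x_n)\Subset U\Subset D_\N.
\]
The components of $U$ are finite. If $y_n$ and $y_n'$ share a component along a subsequence, Lemma~\ref{lem:conn}(4) gives the conclusion along it. So suppose that they do not.

Then there is a path $\gamma_n\subseteq U$, with at most $r_n$ vertices, from $y_n$ to a vertex adjacent to $Y\setminus U$. These paths tend to infinity. Put $\Gamma_n=B_{u_n}(\gamma_n)$. If $u_n\to\infty$ slowly enough, then the $\Gamma_n$ tend to infinity, $\Gamma_\N\Subset D_\N$, and
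\begin{equation}\label{eq:count}
|\Gamma_n|<q_nr_n\quad\text{for almost all }n,
\end{equation}
since $Y$ has bounded degree. Choose $A\subseteq X$ with $\gamma_\N\Subset A\Subset\Gamma_\N$.

We claim that, for almost all $n$, the set $A$ meets every sphere around $x_n$ with integer radius in $(r_n,R_n/2]$. Suppose instead that it misses such a sphere, of radius $t_n$, for all $n$ in an infinite set $M$. Let $Z=\bigcup_{n\in M}B_{t_n}(x_n)$. No edge joins $A\cap Z$ to $A\setminus Z$, so Lemma~\ref{lem:cut} gives a cut of $\gamma_\N$. For almost all $n\in M$ the point $y_n$, and hence all of $\gamma_n$, lies in the part corresponding to $A\cap Z$. Therefore $\gamma_M\Subset Z\Subset U$. This is impossible, as each $\gamma_n$ is adjacent to $Y\setminus U$.

By the claim, there is a set $P_n\subseteq A\cap B_{R_n/2}(x_n)$ of $q_nr_n$ points whose distances from $x_n$ are distinct multiples of $q_n$. By Lemma~\ref{lem:thin}, some infinite union $P_M$ is thin. Let $f$ be a lift of $P_M$ for a small gauge. Almost all its values lie in $\Gamma_\N$, and it is injective off a finite set by Lemma~\ref{lem:conn}(1). If $v_n\in P_n$ and $f(v_n)\in\Gamma_{m_n}$, then $f(v_n)\prec D_n$, while Lemma~\ref{lem:conn}(4) gives $f(v_n)\prec D_{m_n}$. Hence $m_n=n$ eventually. So $f$ injects $P_n$ into $\Gamma_n$ for almost all $n\in M$, contrary to \eqref{eq:count}.
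\end{proof}

\subsection{Lifting nets}

We first write numbers in unary along geodesics.

\begin{lemma}\label{lem:unary}
Let $(\gamma_x)_{x\in S}$ be an infinite scattered family of geodesic segments, where $\gamma_x$ starts at $x$ and has length $L_x\to\infty$. Every $h\colon S\to\N$ with $h(x)\le L_x^5$ is readable.
\end{lemma}
\begin{proof}
Put $b(x)=\lfloor\sqrt{L_x}\rfloor$. For almost all $x$, the number $h(x)$ is determined by $b(x)$ and eleven digits in base $b(x)$. We may therefore assume that $1\le h\le b$.

Choose a set $T_x\subseteq\gamma_x$ of $h(x)$ points at mutual distance at least $b(x)$. The set $T=\bigcup_xT_x$ is scattered. For one small gauge, take a copy $J$ of $T$ and the cells of $(\gamma_x)$. Let $h'(y)$ be the number of points of $J$ in the cell of $y$.

Suppose that $(y_n)$ shadows a sequence $(x_n)$ in $S$. By Lemma~\ref{lem:thin}, we may assume that $\bigcup_nT_{x_n}$ is thin. By Proposition~\ref{prop:thin} and Lemma~\ref{lem:copy}, this set has a lift $f$ with values in $J$ which is injective off a finite set. By \eqref{eq:cells}, the set $f(T_{x_n})$ eventually lies in the cell of $y_n$.

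Suppose that, for infinitely many $n$, this cell contains a further point $j_n\in J$. A subsequence of $(j_n)$ shadows some $(t_n)$ in $T$. Then eventually $t_n\in T_{x_n}$ by \eqref{eq:cells}, and $j_n=f(t_n)$ by Lemma~\ref{lem:copy}(c), a contradiction. Thus $h'(y_n)=h(x_n)$ for almost all $n$.
\end{proof}

For a gauge $\lambda$, a \emph{$\lambda$-net} is a maximal set $S\ni e$ whose distinct points satisfy $d(x,x')>\min(\lambda(x),\lambda(x'))$. It meets every ball $B_\lambda(v)$. The balls $D_x=B_{\lambda(x)/4}(x)$, for $x\in S$, form a scattered family.

\begin{lemma}\label{lem:binary}
Assume \eqref{eq:growth}, and let $S$ be a $\lambda$-net. Every $h\colon S\to\N$ with $1\le h(x)<2^{\lambda(x)^2}$ for almost all $x$ is readable.
\end{lemma}
\begin{proof}
Fix $x\in S$ and abbreviate $\lambda(x)$ to $\lambda$. Let $\gamma$ be a geodesic from $e$ of length $\lfloor\sqrt\lambda\rfloor$, and let $u$ be the largest integer with $V(u)\le\sqrt\lambda$. A given translate of $\gamma$ is within distance $u$ of $g\gamma$ for at most $4\lambda^{3/2}$ elements $g$. There are at least $c_0(\lambda/5)^4$ elements $g\in B_{\lambda/5}(x)$. So for almost all $x$ we can greedily choose translates $\gamma_{x,k}\subseteq D_x$, for $0\le k\le\lambda^2$, at mutual distance greater than $u$. As $u\to\infty$ with $x$, all these segments together form a scattered family.

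Let $T$ consist of the origins $t_{x,k}$ of those $\gamma_{x,k}$ for which the $k$-th binary digit of $h(x)$ is $1$. By Lemma~\ref{lem:unary}, some function $k'$ reads $t_{x,k}\mapsto k$. For one small gauge, take a copy $J$ of $T$ and the cells of $(D_x)$. Let $h'(y)$ be the number whose nonzero binary digits are at the positions $k'(j)$, where $j\in J$ ranges over the cell of $y$.

Suppose that $(y_n)$ shadows a sequence $(x_n)$ in $S$. Let $k_n$ be a nonzero position of $h(x_n)$. Along a subsequence, $(t_{x_n,k_n})$ has a shadow in $J$. By \eqref{eq:cells}, $k_n$ is then eventually a nonzero position of $h'(y_n)$. Conversely, let $j_n\in J$ lie in the cell of $y_n$. A subsequence of $(j_n)$ shadows points of $T$, which eventually lie in $D_{x_n}$ by \eqref{eq:cells}. Then $k'(j_n)$ is a nonzero position of $h(x_n)$. Hence $h'(y_n)=h(x_n)$ for almost all $n$.
\end{proof}

\begin{prop}\label{prop:nets}
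The whole of $X$ is liftable.
\end{prop}
\begin{proof}
It is enough to show that every $\lambda$-net $S$ is liftable. Indeed, composing a nearest point map $X\to S$ with a $\lambda$-lift of $S$ gives a $3\lambda$-lift of $X$. By Proposition~\ref{prop:abelian}, we may assume \eqref{eq:growth}.

For $x\in S\setminus\{e\}$ choose a \emph{parent} $p(x)\in S$ with
\[
|p(x)|<|x|\quad\text{and}\quad d(x,p(x))\le3\lambda(x).
\]
To find one, walk $\lfloor\lambda(x)\rfloor+1$ steps along a geodesic towards $e$, stopping if $e$ is reached, and take a nearest point of $S$. Put $p(e)=e$. This makes $S$ a locally finite rooted tree. Let $S_v$ be the set of descendants of $v$, including $v$.

Put $c(x)=p(x)^{-1}x$. Greedily choose a colouring $\chi\colon S\to\N$, with $1\le\chi(x)\le V(\lambda(x)^{3/2})$, such that distinct points $x,x'$ of the same colour satisfy
\[
d(x,x')>\min(\lambda(x),\lambda(x'))^{3/2}.
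\]
The function $V$ grows at most exponentially. Enumerating $G$ by length, we see from Lemma~\ref{lem:binary} that $c$, $\chi$ and $\psi=\chi\circ p$ are read by functions $c'$, $\chi'$ and $\psi'$.

Fix a small gauge $\rho\le\lambda$, and a copy $J$ of $S$ with its map $\pi$. All shadows and lifts below refer to $\rho$. For $j\in J$, let $p'(j)$ be a point nearest to $j$ among those $j'\in J$ with $\chi'(j')=\psi'(j)$. If there is none, put $p'(j)=j$.

\begin{claim}\label{claim:parent}
If $(j_n)$ in $J$ shadows $(x_n)$ in $S$, then $(p'(j_n))$ shadows $(p(x_n))$.
\end{claim}
\begin{proof}
Write $\lambda_n=\lambda(x_n)$. After passing to a subsequence, $(p(x_n))$ has a shadow $(j_n')$ in $J$. Eventually $\chi'(j_n')=\psi'(j_n)$. By Proposition~\ref{prop:dist}(1),
\[
d(j_n,p'(j_n))\le d(j_n,j_n')=O(\lambda_n).
\]
By Proposition~\ref{prop:dist}(2), $p'(j_n)\prec B_{\lambda_n^{5/4}}(x_n)$. Along a further subsequence, $(p'(j_n))$ shadows some $(x_n'')$ in $S$. Eventually $x_n''$ has the colour of $p(x_n)$, and Lemma~\ref{lem:conn}(2) gives $d(x_n'',p(x_n))=O(\lambda_n^{5/4})$. By the choice of $\chi$, we have $x_n''=p(x_n)$ for almost all $n$.
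\end{proof}

Suppose that $T\subseteq S$ is liftable and $p(T)\subseteq T$. By Lemma~\ref{lem:copy}, $T$ has a lift $f\colon T\to J$. This lift is injective off a finite set, and is unique up to finitely many values. By Claim~\ref{claim:parent},
\begin{equation}\label{eq:tree}
p'(f(x))=f(p(x))\quad\text{and}\quad c'(f(x))=c(x)\quad\text{for almost all }x\in T.
\end{equation}

Assume for a contradiction that $S$ is not liftable. As finite unions of liftable sets are liftable, there is a branch $e=v_0,v_1,\dots$ such that no $S_{v_m}$ is liftable. The branch is linear, and hence liftable. Let $v_m\mapsto w_m$ be a lift with values in $J$. Fix $m_0$ such that, for $m\ge m_0$, the $w_m$ are distinct, $p'(w_{m+1})=w_m$ and $c'(w_{m+1})=c(v_{m+1})$.

Define $a\colon J\to G$ as follows. Put $a(w_{m_0})=v_{m_0}$. For any other $j$ whose iterates under $p'$ reach $w_{m_0}$, put
\[
a(j)=a(p'(j))\,c'(j),
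\]
by recursion on the least number of steps needed. Elsewhere $a$ is arbitrary. Then $a(w_m)=v_m$ for all $m\ge m_0$.

By Lemma~\ref{lem:read}, $a\circ\pi$ does not read the identity of $S_{v_m}$. So for each $m$ there is a sequence $(x^m_n)_n$ in $S_{v_m}$, with a shadow $(j^m_n)_n$ in $J$, such that
\begin{equation}\label{eq:bad}
a(j_n^m)\ne x_n^m\quad\text{for all }n.
\end{equation}
By K\"onig's lemma, after passing to a subsequence, there is a branch from $v_m$ which the tree path to $x^m_{n+1}$ follows until it has left $B_{|x_n^m|}(e)$, for every $n$. Let $T_m$ be the union of the tree paths from $v_m$ to the points $x_n^m$. The part of $T_m$ on this branch is linear, and so is the part off it.

The sets $T_m\subseteq S_{v_m}$ tend to infinity. By two applications of Lemma~\ref{lem:thin}, there is an infinite $M$ such that
\[
T=\{v_m\mid m\in\N\}\cup\bigcup_{m\in M}T_m
\]
is liftable. Note that $p(T)\subseteq T$. Let $f\colon T\to J$ be a lift. Choose $m\in M$, with $m>m_0$, so large that $f(v_m)=w_m$, that \eqref{eq:tree} holds throughout $T_m$, and that $w_{m_0}\notin f(T_m)$. Induction along the tree gives $a(f(x))=x$ for all $x\in T_m$. But $j_n^m=f(x_n^m)$ for almost all $n$, by Lemma~\ref{lem:copy}(c). This contradicts \eqref{eq:bad}.
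\end{proof}

\subsection{From lifts to quasi-isometries}

For each gauge $\lambda$, fix a $\lambda$-lift $f_\lambda\colon X\to Y$. By Proposition~\ref{prop:dist}(1), any two $\lambda$-lifts $f,f'$ of $X$ satisfy
\begin{equation}\label{eq:close}
d(f(x),f'(x))=O(\lambda(x)).
\end{equation}

\begin{lemma}\label{lem:relation}
For every gauge $\lambda$ there are a constant $C$ and a relation $\mathcal R_\lambda\subseteq X\times Y$ which contains the graph of $f_\lambda$, projects onto $Y$, and has the following property. If $(x,y),(x',y')\in\mathcal R_\lambda$ and one of $d(x,x')$ and $d(y,y')$ is at most $1$, then both are at most $C\lambda(x)$.
\end{lemma}
\begin{proof}
Write $f=f_\lambda$. We claim that, for some $K$, the relation
\[
\mathcal R_\lambda=\{(x,y)\mid d(y,f(x))\le K\lambda(x)\}
\]
projects onto $Y$. Otherwise there are $y_n$ with $d(y_n,f(x))>n^2\lambda(x)$ for all $x$. Choose $A\subseteq X$ with $\{y_n\}\Subset A\Subset\bigcup_nB_n(y_n)$. For a small gauge $\mu\le\lambda$, the infinite set $f_\mu(A)$ is almost contained in $\bigcup_nB_n(y_n)$. By \eqref{eq:close}, for arbitrarily large $n$ there is $x$ with $d(y_n,f(x))\le(n+O(1))\lambda(x)$, a contradiction.

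Suppose that no $C$ works, and take pairs $(x_n,y_n),(x_n',y_n')$ which violate the last statement for $C=n$. The relation $\mathcal R_\lambda$ has only finitely many elements over each finite subset of $X$, so $\max(|x_n|,|x_n'|)\to\infty$. If $d(x_n,x_n')\le1$ along a subsequence, Proposition~\ref{prop:dist}(1) gives a contradiction.

Otherwise $d(y_n,y_n')\le1$. It suffices to show that $d(x_n,x'_n)=O(\max(\lambda(x_n),\lambda(x_n')))$, since then $\lambda(x_n')/\lambda(x_n)\to1$. By symmetry assume $|x_n'|\le|x_n|$, so that $d(f(x_n),f(x_n'))=O(\lambda(x_n))$. Suppose that $d_n=d(x_n,x_n')$ satisfies $d_n/\lambda(x_n)\to\infty$ along a subsequence. Put $R_n=\sqrt{d_n\lambda(x_n)}=o(|x_n|)$. By Proposition~\ref{prop:dist}(2), $f(x_n')\prec B_{R_n}(x_n)$. In particular $x_n'\to\infty$, so also $f(x_n')\prec B_\lambda(x_n')$. Lemma~\ref{lem:conn}(2) gives $d_n\le R_n+\lambda(x_n)+O(1)$, which is absurd.
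\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose a gauge $\mu$ with $\mu=o(\lambda)$. Call a relation $\mathcal R\subseteq X\times Y$ \emph{$k$-good at $x$} if:
\begin{enumerate}[label=(\roman*)]
\item $(x,y)\in\mathcal R$ for some $y$ with $d(y,f_\mu(x))\le k\mu(x)$;
\item whenever $(x,y),(x',y')\in\mathcal R$ and one of $d(x,x')$ and $d(y,y')$ is at most $1$, both are at most $k$;
\item whenever $(x,y)\in\mathcal R$ and $d(y,y')\le1$, there is $x'\in B_k(x)$ with $(x',y')\in\mathcal R$.
\end{enumerate}
These conditions define a closed subset of the compact space $2^{X\times Y}$.

Suppose that, for every $k$, no relation is $k$-good everywhere. By compactness, there are finite sets $F_k\subseteq X$ such that no relation is $k$-good at all points of $F_k$. Choose a gauge $\rho\le\mu$ which is at most $\sqrt k$ on $F_k$ for almost all $k$. By Lemma~\ref{lem:relation} and \eqref{eq:close}, there is $C$ such that $\mathcal R_\rho$ is $C\rho(x)$-good at every $x$. For large $k\ge C^2$ this is a contradiction.

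Thus some $\mathcal R$ is $k$-good everywhere. Choose $f(x)$ as in (i). By (iii) and connectedness of $Y$, there is $g\colon Y\to X$ with $(g(y),y)\in\mathcal R$ for all $y$. By (ii), $f$ and $g$ are $k$-Lipschitz, and their compositions are within distance $k$ of the identities. So $f$ is a quasi-isometry. By (i) and Proposition~\ref{prop:dist}(2), it is a $\lambda$-lift.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thmi:main} and~\ref{thmi:approx}]
For Theorem~\ref{thmi:approx}, identify the coronas by $\Phi$. Let $([h_k])$ be dense in $A$, and write $\Phi([h_k])=[h_k']$. By diagonalisation there is a gauge $\lambda$ such that, for each $k$, the oscillation of $h_k'$ on $B_\lambda(x)$ tends to $0$. Let $f$ be a quasi-isometry which is a $\lambda$-lift.

Suppose that $x_n\to\infty$, $h_k(f(x_n))\to s$ and $h_k'(x_n)\to t$. As a function on $\nu$, the class $[h_k]$ equals $s$ on the nonempty set $\{f(x_n)\}^\nu$. It equals $t$ on $(\bigcup_nB_\lambda(x_n))^\nu$, which contains that set. So $s=t$. Hence $h_k\circ f-h_k'\in C_0(G)$ for every $k$, as required.

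For Theorem~\ref{thmi:main}, quasi-isometries induce homeomorphisms of coronas. Conversely, suppose that the coronas are homeomorphic. If one of the groups is not virtually cyclic, Theorem~\ref{thmi:approx} applies. Otherwise both groups are finite or both are quasi-isometric to $\Z$, according to whether the corona is empty.
\end{proof}

\section{Corollaries and concluding remarks}\label{S:cor}

\subsection{Ideals of uniform Roe algebras}\label{ss:ideals}

\begin{proof}[Proof of Theorem~\ref{thmi:ideals}]
Quasi-isometric groups have Morita equivalent uniform Roe algebras \cite{BNW}, and hence isomorphic ideal lattices.

Conversely, the compact operators form the least nonzero ideal of a uniform Roe algebra. An isomorphism of ideal lattices therefore induces one for the quotients by the compacts. The ideal lattice of a unital \cstar-algebra is the lattice of open subsets of its primitive ideal space. This lattice determines the sobrification of that space, and hence its algebra of bounded continuous functions. By the Dauns--Hofmann theorem, the latter is the center of the algebra. Here the two centers are $C_\nu(G)$ and $C_\nu(H)$, by \cite[Proposition 3.6]{BBFVW}. Theorem~\ref{thmi:main} concludes the proof.
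\end{proof}

The same proposition of \cite{BBFVW} identifies the center of the quasi-local algebra modulo the compacts with $C_\nu(G)$. So the ideal lattice of the quasi-local algebra also determines $G$ up to quasi-isometry.

\subsection{Homeomorphisms of Higson coronas}

\begin{proof}[Proof of Theorem~\ref{thmi:homeo}]
For a quasi-isometry $f$ of $G$, concavity shows that $\lambda(f(x))$ is comparable to $\lambda(x)$. Hence $N_\lambda$ is a normal subgroup, and two quasi-isometries agree modulo $N_\lambda$ exactly when their distance is $O(\lambda)$. Gauges are directed downwards by eventual domination.

Let $(g_\lambda)$ represent an element of the inverse limit, and let $h\in C_h(G)$. For small $\lambda$, the oscillation of $h$ on $B_{\lambda(x)^2}(x)$ tends to $0$. The class $[h\circ g_\mu]$ is then the same for all $\mu\le\lambda$. Sending $[h]$ to this class defines a unital $^*$-endomorphism of $C_\nu(G)$. On spectra this construction respects products and the identity, so it gives a homomorphism from the inverse limit to $\Homeo(\nu G)$.

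The homomorphism is onto. Given a homeomorphism, Theorem~\ref{thm:main} provides quasi-isometries $g_\lambda$ which are $\lambda$-lifts. They are compatible by \eqref{eq:close}, and they induce the given homeomorphism by the proof of Theorem~\ref{thmi:approx}.

For injectivity, suppose that $g_\lambda\notin N_\lambda$. Choose $x_n$ such that $d_n=d(g_\lambda(x_n),x_n)$ satisfies $d_n/\lambda(x_n)\to\infty$, and put $R_n=\sqrt{d_n\lambda(x_n)}$. Along a subsequence, $\{x_n\}$ diverges from $\bigcup_nB_{R_n}(g_\lambda(x_n))$. Some $h\in C_h(G)$ therefore tends to $0$ on the first set and to $1$ on the second. Then $[h\circ g_\mu]\ne[h]$ for every $\mu\le\lambda$.

It remains to show that some $N_\lambda$ is trivial in the two stated cases. Suppose that $\QI(G)$ is countable, and let $f_1,f_2,\dots$ represent its nontrivial elements. For $i\le k$ choose $x_{i,k}$ with $d(f_i(x_{i,k}),x_{i,k})\ge k^2$. Any gauge which is at most $k$ on $\{x_{i,k}\mid i\le k\}$ for almost all $k$ works.

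In the second case, every quasi-isometry of the symmetric space is at bounded distance from an isometry, by Kleiner and Leeb \cite{KL}. An isometry with sublinear displacement fixes the visual boundary pointwise, and so is the identity.
\end{proof}

\subsection{Concluding remarks}\label{ss:remarks}

\subsubsection{The integers}
Assume CH. Brian \cite{Brian} proved that some automorphism $\theta$ of $\mathcal P(\N)/\mathrm{Fin}$ conjugates the shift to its inverse. The induced automorphism of $\ell_\infty/c_0$ preserves the fixed algebra of the shift, which is $C_\nu(\N)$. Extend it to $C_\nu(\Z)$ by the identity on the negative half-line.

Let $u(n)=e^{i\log(1+|n|)}$, and divide $\N$ into three sets according to the third of the circle which contains $u(n)$. As $n$ grows, these sets are visited in cyclic order. Their images under $\theta$ are eventually visited in the opposite order. So the argument of $\theta([u])$, chosen with increments tending to $0$, tends to $-\infty$ along $\N$. For every quasi-isometry $f$ of $\Z$, the argument of $u\circ f$ tends to $+\infty$. Thus Theorem~\ref{thmi:approx} fails for $\Z$ under CH.

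\subsubsection{Other spaces}
The group structure was used to find diverging rays and to make room for labels. The results of \S\ref{S:prelim} need no symmetry, but they do need balls to be connected. We leave the following questions open.

\begin{problem}
For which connected graphs of bounded degree, in place of $G$, does the conclusion of Theorem~\ref{thmi:approx} hold in ZFC? Does Theorem~\ref{thmi:approx} remain true, with coarse equivalences, when $Y$ is an arbitrary u.l.f.\ metric space?
\end{problem}

\end{document}
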